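\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\hh}{\mathbf{h}}
\newcommand{\qq}{\mathbf{q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Res}{Res}
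\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Hom}{Hom}

\title[The biquadratic fundamental lemma]{Hall Algebras, Fourier Transforms, and the Biquadratic Fundamental Lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the biquadratic fundamental lemma conjectured by Howard and Li, for $\GL_{2n}$ over any $p$-adic field and for every spherical Hecke function. It equates a count of lattices attached to two different quadratic extensions with a signed count attached to the third quadratic subfield of their compositum. For $n\ge 3$ it was open even for the unit function. The proof lets several Hall algebras act on one space of matrices through the same Fourier transform.

We also deduce the arithmetic version of the conjecture, which computes the intersection number of the corresponding cycles in Lubin-Tate space.
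\end{abstract}

\maketitle

\section{Introduction}

A quadratic extension $E$ of a $p$-adic field $F$ gives a subgroup $\GL_n(E)$ of $\GL_{2n}(F)$. The fundamental lemma of Guo \cite{Guo} compares orbital integrals for two copies of this subgroup with those for $\GL_n(F)\times\GL_n(F)$, and is proved by reduction to base change. Howard and Li \cite{HL} conjectured that a comparison persists when the two copies come from \emph{different} quadratic extensions, as in the Gross-Kohnen-Zagier theorem. Guo's reduction does not apply to this biquadratic case. Howard and Li proved their conjecture for $n=1$, and Li \cite{Li4} proved it for the unit function when $n=2$, and for special families of orbits in higher rank. In Theorem~\ref{thm:FL} we prove it for all $n$ and all spherical functions.

Howard and Li also made an arithmetic conjecture, likewise known for $n\le2$, which relates the derivative of the same orbital integral to an intersection number. We prove it in Theorem~\ref{thm:AFL}.

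Our argument has two points of contact with the work of Shen and Van Peski \cite{SV} on groups with pairings. One is that both organize counts of lattices with extra structure into a module over the Hall algebra, where Hall-Littlewood polynomials at other values of the parameter appear. The other is their method of sorting homomorphisms of finite modules by their image, and then treating a prime power as a free variable. A classical identity that we prove in this way, Lemma~\ref{lem:hom}, enters both proofs: we use one of its values for the first theorem and its derivative for the second.

\subsection{Lattices with two quadratic structures}
We work in the following setting.
\begin{enumerate}
\item $F$ is a finite extension of $\mathbb Q_p$, with $p=2$ allowed. It has ring of integers $\oo$, uniformizer $\pi$, valuation $v$, and residue field of order $q$.
\item $E_1/F$ is the unramified quadratic extension, and $E_2/F$ is a ramified one.
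\item $E_3$ is the third quadratic subfield of $E_1E_2$, and $E_0=F\times F$. A bar denotes the involution of $E_i$, and $\oo_i$ is its maximal order.
\item $\oo_i=\oo[\zeta_i]$, where $\zeta_0=(1,0)$, $\zeta_1$ is any generator, $\zeta_2$ is a uniformizer, and $\zeta_3=\zeta_1\zeta_2+\bar\zeta_1\bar\zeta_2$.
\item $G=\GL_{2n}(F)$, $K=\GL_{2n}(\oo)$, and $\cH=C_c(K\backslash G/K)$.
\end{enumerate}
The element $\zeta_3$ does generate $\oo_3$, because $\zeta_3-\bar\zeta_3=(\zeta_1-\bar\zeta_1)(\zeta_2-\bar\zeta_2)$ and $E_2,E_3$ have the same discriminant ideal. Its minimal polynomial $e(T)$ is therefore Eisenstein.

Let $(a,b)$ be $(0,3)$, which we call the \emph{split side}, or $(1,2)$, the \emph{nonsplit side}. Suppose $E_a$ and $E_b$ are embedded in a central simple $F$-algebra of degree $2n$, which is free over each of them. Put
\begin{equation}
\w=\zeta_a\zeta_b+\bar\zeta_b\bar\zeta_a,\qquad \z=\zeta_a\zeta_b-\zeta_b\zeta_a .
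\end{equation}
By \cite[\S2]{HL}, $\w$ commutes with $E_a$ and $E_b$, we have $\z x=\bar x\z$ for $x$ in either algebra, and $\z^2=e(\w)$. The reduced characteristic polynomial of $\w$ is $\delta^2$, for a monic $\delta\in F[T]$ of degree $n$ called the \emph{invariant} of the pair. It differs from the invariant in \cite{HL} by the substitution $T\mapsto\bar\zeta_3+(\zeta_3-\bar\zeta_3)T$ and a scalar.

We call $\delta$ \emph{regular} if it is separable and prime to $e$. The centralizer of the pair is then $L=F[T]/(\delta)$. Let $\Gamma\subset L^\times$ be generated by one uniformizer from each field factor. Every regular $\delta$ comes from a pair in $M_{2n}(F)$ on the split side. We call $\delta$ \emph{realized} if it also comes from one on the nonsplit side.

For a regular pair acting on $F^{2n}$, let $\cL_i$ be the set of $\oo_i$-stable lattices. We write $[\La:\La']$ for the relative length of two lattices, and put $f(g\oo^{2n},g'\oo^{2n})=f(g^{-1}g')$ for $f\in\cH$. In the normalization of Li and Mihatsch \cite[\S2]{LM}, the two orbital integrals are
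\begin{align}
O'_\delta(f)&=\sum_{\Gamma\backslash(\cL_1\times\cL_2)}f(\La_1,\La_2),\label{eq:O12}\\
O_\delta(f,s)&=\sum_{\Gamma\backslash(\cL_0\times\cL_3)}(-1)^{i^+}q^{(i^--i^+)s/2}f(\La_0,\La_3),\label{eq:O03}
\end{align}
where $i^+=[\La_3:\oo_3\zeta_0\La_0]$ and $i^-=[\La_3:\oo_3\bar\zeta_0\La_0]$. We set $O'_\delta=0$ if $\delta$ is not realized.

\begin{theorem}\label{thm:FL}
For every $n\ge1$, every regular $\delta$, and every $f\in\cH$,
\[
O_\delta(f,0)=O'_\delta(f).
\]
\end{theorem}

This is the biquadratic case of \cite[Conjecture 3.4.1]{HL}, with the sign fixed as in \cite{LM}.

The proof rests on the fact that the vector space $M_{2n}(F)$ has a second ring structure, that of $M_n(E_a\otimes E_b)$. Its Fourier transform is essentially the same for both structures. Let $\cU$ be the unit group of $M_{2n}(\oo)$ for the second one. The comparison is easy for $\one_{\cU}$, and we propagate it along the chain
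\begin{equation}\label{eq:chain}
\one_{\cU}\ \xrightarrow{\ \text{Hall algebra of }E_a\otimes E_b\ }\ \one_{M_{2n}(\oo)}\ \xrightarrow{\ \text{restriction}\ }\ \one_K\ \xrightarrow{\ \text{Hall algebra of }F\ }\ \cH .
\end{equation}
Each Hall algebra has generators which act by two Fourier transforms and two truncations (Lemma~\ref{lem:fourier}). So it suffices to know that the Fourier transform respects the comparison (Theorem~\ref{thm:fourier}). We prove this by Poisson summation.

\begin{rmk}
The global argument follows the method of Waldspurger \cite{Wal}, which C.~Zhang \cite{Zh} adapted to the tangent spaces in Guo's setting. The use of a Fourier transform to prove a fundamental lemma is in the spirit of Beuzart-Plessis \cite{BP}. Recently Mao and Wan \cite{MW} used Godement-Jacquet transforms to prove the fundamental lemma for a different comparison, between general linear and orthogonal groups.
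\end{rmk}

\subsection{Intersections in Lubin-Tate space}
Let $\mathbb X$ be the one-dimensional formal $\oo$-module of height $2n$ over $\overline{\mathbb F}_q$. A pair $\beta$ of embeddings of $\oo_1$ and $\oo_2$ into its endomorphism ring defines two closed formal subschemes of its deformation space, the loci to which the two actions lift. Let $I(\beta)$ be the length of their intersection. If the invariant $\delta$ of $\beta$ is regular, then $L$ is a field, and we write $r_L$ for its residue degree over $F$. Put
\[
\partial O_\delta(f)=\frac1{\log q}\frac{d}{ds}\Big|_{s=0}O_\delta(f,s).
\]

\begin{theorem}\label{thm:AFL}
If $\beta$ has regular invariant $\delta$, then $\partial O_\delta(\one_K)=r_L\,I(\beta)$.
\end{theorem}

This is the arithmetic biquadratic fundamental lemma of \cite{HL}, in the normalization of \cite{LM}. There one intersects on the whole Rapoport-Zink space modulo $\Gamma$. Its components are indexed by $\mathbb Z$, the cycle for $E_1$ lies on every second one, and $\Gamma$ shifts them by $2r_L$. This accounts for the factor $r_L$.

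The geometric input is the formula of Howard and Li \cite[Theorem A]{HL}, which extends one of Li \cite{Li}. Fix embeddings of $\oo_1,\oo_2$ in $M_{2n}(\oo)$, let $\delta'_g$ be the invariant of $(E_1,gE_2g^{-1})$, and give $K$ volume one. With $\kappa_N(q)=\prod_{i=1}^N(1-q^{-i})$, their formula reads
\begin{equation}\label{eq:HL}
I(\beta)=c_0\int_K|\Res(\delta,\delta'_g)|^{-1}dg,\qquad c_0=\frac{\kappa_{2n}(q)}{\kappa_n(q^2)\kappa_n(q)}.
\end{equation}
The discriminant factor in \cite{HL} is absorbed by our change of variable. Thus Theorem~\ref{thm:AFL} is the case $f=\one_K$ of the following.

\begin{proposition}\label{prop:derivative}
If $\delta$ is regular, irreducible and not realized, then for every $f\in\cH$,
\[
\partial O_\delta(f)=r_L\,c_0\int_Gf(g)\,|\Res(\delta,\delta'_g)|^{-1}dg .
\]
\end{proposition}

\begin{rmk}
The conjectures of \cite{HL} are also posed over local function fields, which we do not treat. For general $f$ we prove only the analytic formula above, and do not discuss Hecke correspondences on Lubin-Tate space.
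\end{rmk}

\subsection{Plan of paper}
Section~\ref{sec:prelim} sets up Hall algebras, Hecke rings and orbital integrals. Section~\ref{sec:FL} deduces Theorem~\ref{thm:FL} from the compatibility with the Fourier transform, which is proved in Section~\ref{sec:global}. Section~\ref{sec:AFL} proves Proposition~\ref{prop:derivative}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Hall algebra}
The Hall algebra of $\oo$ has a basis $u_\lambda$ indexed by the types of finite $\oo$-modules, and its structure constants count submodules of given type and cotype. The map $u_\lambda\mapsto q^{-n(\lambda)}P_\lambda(x;q^{-1})$ identifies it, over $\mathbb C$, with the ring of symmetric functions. It sends $\hh_k=\sum_{|\lambda|=k}u_\lambda$ to the complete symmetric function, so the $\hh_k$ are generators. See \cite[Chapters II, III]{Mac}.

For a finite module $N$, let $l(N)$ be its length and $r(N)$ its minimal number of generators. Write $(y;q)_r=\prod_{i=0}^{r-1}(1-yq^i)$. The next identity is classical, and we prove it by the method of \cite[\S5]{SV}.

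\begin{lemma}\label{lem:hom}
For every finite $\oo$-module $N$ and an indeterminate $Y$,
\[
\sum_{N'\subset N}Y^{l(N')}(Y^{-1};q)_{r(N')}=Y^{l(N)}.
\]
\end{lemma}

\begin{proof}
At $Y=q^k$ the right side is $\#\Hom(\oo^k,N)$. By Nakayama's lemma, the summand counts the maps with image $N'$. Two Laurent polynomials that agree at all these points are equal.
\end{proof}

The derivative at $Y=1$ gives
\begin{equation}\label{eq:length}
l(N)=\sum_{0\ne N'\subset N}(q;q)_{r(N')-1}.
\end{equation}
The value at $Y=q^{-1}$ gives $\sum_{N'}(q;q)_{r(N')}q^{l(N/N')}=1$. In the Hall algebra this says
\begin{equation}\label{eq:hq}
\hh_k=\sum_{j=0}^kq^{k-j}\,\qq_j\hh_{k-j},\qquad\text{where }\ \qq_j=\sum_{|\lambda|=j}(q;q)_{\lambda'_1}u_\lambda .
\end{equation}
So $\qq_j$ corresponds to the one-row Hall-Littlewood function $Q_{(j)}(x;q)$, with parameter $q$ in place of $q^{-1}$. Since $\qq_0=1$, we can solve \eqref{eq:hq} for $\hh_k$ when $k\geq1$. This expresses it as a polynomial in $\qq_1,\dots,\qq_k$ whose coefficients depend only on $q$.

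\subsection{Hecke rings and the Fourier transform}
Let $A$ be a finite product of finite extensions of $F$, with maximal order $\oo_A$. Grade the spherical Hecke ring of $\GL_N(A)$, which is commutative, by
\[
\deg x=v(\Nm_{A/F}\det x).
\]
Let $\Pi_k$ be multiplication by the indicator function of $\{\deg=k\}$, and put $\check f(x)=f(x^{-1})$.

If $A$ is a field, its Hall algebra maps to the Hecke ring, with $u_\lambda$ going to the indicator function of the integral matrices with cokernel of type $\lambda$ \cite[V (2.6)]{Mac}. For general $A$, form the tensor products over the field factors of the images of $\sum\hh_k$ and of $\sum\qq_j$. We again write $\hh_k$ and $\qq_j$ for their parts of degree $k$ and $j$. Thus $\hh_k=\Pi_k\one_{M_N(\oo_A)}$. Relation \eqref{eq:hq} holds with the same $q$ for every $A$, since an integral matrix of degree $k$ has a cokernel of order $q^k$.

Fix a character $\psi_A$ of $A$ with conductor $\oo_A$. Let $\cF$ be the Fourier transform on $M_N(A)$ with kernel $\psi_A(\tr xx')$, where $M_N(\oo_A)$ has volume one. Let $\varpi$ generate the radical of $\oo_A$, let $r$ be the degree of the scalar matrix $\varpi$, and let $\mathbf e$ be the indicator function of $\varpi^{-1}\GL_N(\oo_A)$. The first formula below is the unramified functional equation of \cite{GJ}.

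\begin{lemma}\label{lem:fourier}
For a spherical function $f$ of degree $k$,
\begin{equation}\label{eq:Ff}
\cF f=\epsilon\, q^{-Nk}\sum_{j\ge0}\mathbf e*\qq_j*\check f,\qquad \epsilon=\pm q^{-r(N+1)/2},
\end{equation}
with a sign depending only on $A$ and $N$. Consequently
\begin{equation}\label{eq:action}
\qq_j*f=q^r\,\Pi_{k+j}\,\cF\,\Pi_{-r-k}\,\cF f .
\end{equation}
\end{lemma}

\begin{proof}
Write $f$ as an integral of translates of the unit $\hh_0$. This gives $\cF f=q^{-Nk}(\cF\hh_0)*\check f$. So we may assume $f=\hh_0$, and then that $A$ is a field, with residue field of order $Q$.

The function $\cF\hh_0$ is supported on $\varpi^{-1}M_N(\oo_A)$. Let $x$ be integral, of corank $c$ modulo $\varpi$. Then $Q^{N^2}\cF\hh_0(\varpi^{-1}x)$ is the sum of $\psi_A(\varpi^{-1}\tr xg)$ over $g\in\GL_N(\mathbb F_Q)$. Apply M\"obius inversion on the image of $g$. Only subspaces of $\ker x$ contribute, and the sum becomes
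\[
\sum_{i=0}^c\binom ci_Q(-1)^{N-i}Q^{\binom{N-i}2+Ni}=(-1)^NQ^{\binom N2}(Q;Q)_c .
\]
This proves \eqref{eq:Ff}. In particular $\Pi_{-r-k}\cF f=\epsilon q^{-Nk}\mathbf e*\check f$. Its Fourier transform is $\epsilon^2q^{Nr}\sum_j\qq_j*f$, and $\epsilon^2q^{Nr}=q^{-r}$.
\end{proof}

\subsection{Pairs of embeddings and orbital integrals}\label{ss:pairs}
In this subsection $F$ may be any field of characteristic zero, and $E_1,E_2$ any quadratic \'etale algebras with generators $\zeta_1,\zeta_2$.

We use the following facts from \cite[Proposition 2.5.6, Corollary 2.5.7]{HL}; see also \cite[\S2.1]{LM}. For regular $\delta$ there is a quaternion algebra
\[
B_\delta=(E_a\otimes L)\oplus(E_a\otimes L)\z,\qquad \z^2=e(T),
\]
over $L$, generated by $E_a$ and $E_b$, with $\w=T$. Pairs with invariant $\delta$ are the same as embeddings of $B_\delta$, and any two in the same algebra are conjugate. In particular, $\delta$ is realized if and only if the algebra $B_\delta$ for $(1,2)$ is isomorphic to $M_2(L)$.

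View $M_{2n}(F)=M_2(F)\otimes M_n(F)$ as $2\times2$ block matrices, and embed $E_i$ in $M_2(F)$ by
\[
\zeta_0=\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad \zeta_i=\begin{pmatrix}0&-\Nm\zeta_i\\1&\tr\zeta_i\end{pmatrix}\quad(i=1,2,3).
\]
Let $H_i=\GL_n(E_i)$ be the centralizer of $E_i$ in $G$. To $g\in G$ attach the pair $(E_a,gE_bg^{-1})$. Its invariant is written $\delta_g$ on the split side and $\delta'_g$ on the nonsplit side. A nonempty fibre over a regular $\delta$ is one orbit of $H_a\times H_b$, acting by $g\mapsto h_a^{-1}gh_b$, with stabilizer $L^\times$.

Let $\dagger$ be the tensor product of the adjugate on $M_2$ and the transpose on $M_n$. This anti-involution preserves the determinant and each $H_i$. Applying it to $\w$ shows that $(E_b,g^\dagger E_a(g^\dagger)^{-1})$ has the same invariant as $(E_a,gE_bg^{-1})$. We equip $M_{2n}(F)$ with the pairing $\tr(gg'^\dagger)$.

\begin{lemma}\label{lem:split}
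If $E_1$ is split, there are $k_1,k_2\in\GL_2(F)$ such that $g\mapsto k_1gk_2^{-1}$ carries the action of $H_0\times H_3$ to that of $H_1\times H_2$, and preserves the invariant, the determinant and the pairing.
\end{lemma}

\begin{proof}
Let $t,t'$ be the eigenvalues of $\zeta_1$. Choose $k_1,k_2$ with $k_1^{-1}\zeta_1k_1=t\zeta_0+t'\bar\zeta_0$ and $k_2\zeta_3k_2^{-1}=t\zeta_2+t'\bar\zeta_2$. The expression $\w(x,y)=xy+\bar y\bar x$ is bilinear and satisfies $\w(\bar x,y)=\w(x,\bar y)$, so the invariants agree. Multiplying $k_1$ by a diagonal matrix, we arrange $\det k_1=\det k_2$, which gives the rest.
\end{proof}

Write $g\zeta_3g^{-1}=\left(\begin{smallmatrix}*&x^+\\x^-&*\end{smallmatrix}\right)$ and put $\omega^\pm(g)=\det g\,\det x^\pm$. If $g^+$ and $g^-$ are the top and bottom $n$ rows of $g$, then $\omega^\pm(g)$ is, up to sign, the determinant of the matrix with rows $g^\pm$ and $g^\pm\zeta_3$. On the split side,
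\begin{equation}\label{eq:omega}
\omega^+(g)\omega^-(g)=\pm\det(g)^2\det\z .
\end{equation}
The condition $\omega^-(g)\ne0$ says that the rows of $g^-$ form an $E_3$-basis. So every such $g$ is uniquely of the form
\begin{equation}\label{eq:cell}
g=\diag(m,1)\,u(y)\,h,\qquad u(y)=\begin{pmatrix}1&y\\0&1\end{pmatrix},
\end{equation}
with $m\in\GL_n(F)$, $y\in M_n(F)$ and $h\in H_3$. Direct multiplication gives
\begin{equation}\label{eq:cellinv}
\delta_g=\det(T-y),\qquad\omega^-(g)=\det h,\qquad\omega^+(g)=\pm\det(m)^2\det e(y)\det h .
\end{equation}

Now let $F$ be local, and let $\eta$ be the character of $F^\times$ attached to $E_1$. Put $\Omega(g)=\eta(\omega^-(g))$, so that $\Omega(h_0^{-1}gh_3)=\eta(\det h_3)\Omega(g)$. Give each orbit the quotient measure of $L^\times\backslash(H_a\times H_b)$. In the non-archimedean case, maximal compact subgroups have volume one. For a function $f$ on $G$ define
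\[
O_\delta(f,s)=\int_{\delta_g=\delta}f(g)\,\Omega(g)\left|\frac{\omega^-(g)}{\omega^+(g)}\right|^{s/2},\qquad O'_\delta(f)=\int_{\delta'_g=\delta}f(g),
\]
and write $O_\delta(f)=O_\delta(f,0)$. These agree with \eqref{eq:O12} and \eqref{eq:O03}, because $i^\pm=v(\det x^\mp)-v(\det g)$ for the lattices $\La_0=\oo^{2n}$ and $\La_3=g\oo^{2n}$.

\begin{lemma}\label{lem:weyl}
Let $F$ be non-archimedean and $f\in C_c^\infty(G)$. Then $O_\delta(f)$ and $O'_\delta(f)$ are locally constant on the regular set. The images of the measures $\Omega f\,dg$ and $f\,dg$ under $\delta_g$ and $\delta'_g$ are
\[
c\,J(\delta)O_\delta(f)\,d\delta\qquad\text{and}\qquad c'J(\delta)O'_\delta(f)\,d\delta ,
\]
where the constants $c,c'>0$ and the positive function $J$ do not depend on $f$.
\end{lemma}

\begin{proof}
Over the regular set the invariant is a submersion, by \eqref{eq:cellinv} and Lemma~\ref{lem:split}. An invariant volume form on $G$, divided by $d\delta$, is an invariant form on each fibre. It is therefore a function of $\delta$ times the quotient of the invariant forms on $H_a\times H_b$ and $L^\times$. By Lemma~\ref{lem:split}, applied over an extension which splits $E_1$, this function is the same on both sides up to a constant. Integration along the fibres gives all the claims.
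\end{proof}

\section{The Fundamental Lemma}\label{sec:FL}

\subsection{Matching functions}
We return to the setting of the introduction. Fix a dense number field $\FF_0\subset F$. The theorems do not depend on the generators $\zeta_1,\zeta_2$, so by Krasner's lemma we may assume that their minimal polynomials have coefficients in $\FF_0$. Fix a character $\psi$ of $F$ with conductor $\oo$ which is a local component of a character of $\A_{\FF_0}/\FF_0$. Let $\widehat\Phi$ be the Fourier transform of $\Phi\in C_c^\infty(M_{2n}(F))$ with kernel $\psi(\tr gg'^\dagger)$ and self-dual measure.

\begin{defi}
The \emph{orbital series} of $\Phi$ on the split side is
\[
O_\delta[\Phi]=\sum_kO_\delta(\Phi\one_{\{v(\det)=k\}})X^k\in\mathbb C((X)),
\]
and $O'_\delta[\Phi]$ is defined in the same way. We say that $\Phi$ \emph{matches} $\Phi'$, and write $\Phi\sim\Phi'$, if $O_\delta[\Phi]=O'_\delta[\Phi']$ for every regular $\delta$, realized or not.
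\end{defi}

The following theorem is proved in Section~\ref{sec:global}, independently of the rest of this section.

\begin{theorem}\label{thm:fourier}
There is a sign $\sigma$ such that $\Phi\sim\Phi'$ implies $\widehat\Phi\sim\sigma\widehat{\Phi'}$.
\end{theorem}

\subsection{The second ring structure}
We will use twice the following standard fact. For elements $x,y$ of a quaternion algebra, the Gram determinant of $1,x,y,xy$ for the reduced trace form is
\begin{equation}\label{eq:gram}
-\operatorname{Nrd}(xy-yx)^2 .
\end{equation}

Let $A=E_a\otimes E_b$. This is $E_3\times E_3$ on the split side and $E_1E_2$ on the nonsplit side. Since $E_a$ is unramified, $\oo_A=\oo_a\otimes\oo_b$. It acts on $M_2(\oo)$ by left and right multiplication.

Choose $s_0\in\GL_2(\oo)$ such that the commutator of $\zeta_a$ and $s_0\zeta_bs_0^{-1}$ lies in $\GL_2(\oo)$. On the nonsplit side $s_0=1$ works, since $\zeta_1,\zeta_2$ have no common eigenvector over $\overline{\mathbb F}_q$. On the split side $s_0=u(1)$ works, since $e(1)$ is a unit. By \eqref{eq:gram}, $M_2(\oo)$ is free over $\oo_A$ with basis $s_0$. This identifies
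\begin{equation}\label{eq:second}
M_{2n}(F)=M_n(A),\qquad M_{2n}(\oo)=M_n(\oo_A).
\end{equation}
Let $\ell(g)$ be the degree of $g$ as an element of $M_n(A)$, and let $\cU_{ab}=\GL_n(\oo_A)$.

\begin{lemma}\label{lem:ell}
On both sides, $\ell(g)=2v(\det g)+v(\det\z)$. For regular $g$ we have $v(\det\z)=v(\Nm_{L/F}e(T))$, so truncation to $\{\ell=k\}$ preserves matching.
\end{lemma}

\begin{proof}
Diagonalize $\zeta_a$ and $\zeta_b$ over $\overline F$. Then $\Nm_{A/F}\det_Ag$ is a constant times the product of the determinants of the four blocks of $g$. By the computation giving \eqref{eq:omega}, so is $\det(g)^2\det\z$. Both are units at $g=s_0$. The last assertion follows from $\z^2=e(\w)$.
\end{proof}

\subsection{The comparison in degree zero}
For a lattice $\La$ and a quadratic order $\oo[\zeta]$ acting on the ambient space, let $\La^\circ=\{x\in\La:\zeta x\in\La\}$. This is the largest $\zeta$-stable sublattice of $\La$. Multiplication by $\zeta$ gives an isomorphism
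\begin{equation}\label{eq:circ}
\La/\La^\circ\cong\oo[\zeta]\La/\La .
\end{equation}

\begin{proposition}\label{prop:anchor}
We have $\one_{\cU_{03}}\sim\one_{\cU_{12}}$.
\end{proposition}

\begin{proof}
Consider a regular pair on either side. Write $\zeta,\varpi$ for the operators $\zeta_a,\zeta_b$, and put $k=-v(\det\z)/2$. On $\cU_{03}$ both $\omega^\pm$ are integral and their product is a unit, so $\Omega=1$ there. By Lemma~\ref{lem:ell}, the orbital series is therefore $X^k$ times the number of $\Gamma$-orbits of pairs $\La_b\subset\La_a$ with $[\La_a:\La_b]=k$.

Let $\La\in\cL_b$, and form $\La^\circ$ with respect to $\zeta$. Then $\z\La^\circ\subset\oo_a\La$. By \eqref{eq:circ}, this inclusion has colength $2[\oo_a\La:\La]-2k$. Hence
\begin{equation}\label{eq:ineq}
[\oo_a\La:\La]\ge k ,
\end{equation}
and the pairs to be counted are the pairs $(\oo_a\La,\La)$ for which equality holds.

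We claim that equality holds if and only if $\w$ is invertible and $\La$ is stable under $y=\w^{-1}$ and $y\zeta$. Suppose equality holds, and let $\La_a=\oo_a\La$. Then $\z^{-1}\La_a=\La^\circ\subset\La\subset\La_a$. So every eigenvalue $t$ of $\w$ has $|e(t)|\ge1$. As $e$ is Eisenstein, $|t|\ge1$ and $|e(t)|=|t|^2$. Thus $\w\z^{-1}$ has unit determinant. The operator $\w+\z=\zeta\varpi+\bar\zeta\bar\varpi$ maps $\La$ into $\La_a$, so $\w\z^{-1}$ maps $\La_a$ into itself, and hence onto itself. Therefore $y\La_a=\z^{-1}\La_a\subset\La$, as claimed.

Conversely, suppose $\La$ is stable under $y$ and $y\zeta$. Then $y$ has integral eigenvalues, so $v(\det y)=2k$. Also $y\oo_a\La\subset\La^\circ$. By \eqref{eq:circ} we get $2[\oo_a\La:\La]\le2k$, which is equality in \eqref{eq:ineq}.

It follows that both orbital series vanish unless $y=T^{-1}$ is an integral element of $L$. Suppose it is, and put $R=\oo[y]$ and $\theta=y\zeta\in B_\delta$. The reduced traces and norms of $\theta$ and $\varpi$ lie in $R$, and $\theta\varpi$ has reduced trace $1$. So $1,\theta,\varpi,\theta\varpi$ span an $R$-order in $B_\delta$. Moreover
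\[
(\theta\varpi-\varpi\theta)^2=y^2e(y^{-1})\in1+\pi R .
\]
By \eqref{eq:gram} the order is Azumaya. Since $R$ is a product of complete local rings with finite residue fields, the order is isomorphic to $M_2(R)$. In particular $\delta$ is realized. By the claim, we are counting the lattices stable under this order. By Morita equivalence they correspond, $L^\times$-equivariantly, to the $R$-stable lattices in $L$. This description is the same on both sides.
\end{proof}

\subsection{The Hall algebra actions}
We now follow the chain \eqref{eq:chain}.

\begin{proof}[Proof of Theorem~\ref{thm:FL} from Theorem~\ref{thm:fourier}]
First use the ring structure \eqref{eq:second}. Define $\lambda:A\to F$ by $\lambda(x_a\otimes x_b)=\tr(x_as_0x_bs_0^\dagger)$. Our pairing becomes $\lambda(\tr(x\,{}^t\bar x'))$, where the bar acts on both factors of $A$. Since $M_{2n}(\oo)$ is self-dual, $\psi\circ\lambda$ has conductor $\oo_A$.

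On the nonsplit side, $x\mapsto{}^t\bar x$ fixes every spherical function on $M_n(A)$. On the split side, it acts on them by exchanging the two factors. This exchange commutes with $\cF$ and the $\Pi_k$, so it cancels when we transform twice. Hence \eqref{eq:action} holds on both sides with $\Phi\mapsto\widehat\Phi$ in place of $\cF$, and with the same value $r=2n$.

By Theorem~\ref{thm:fourier} and Lemma~\ref{lem:ell}, and since $\sigma^2=1$, we conclude that
\begin{equation}\label{eq:module}
f\sim f'\quad\Longrightarrow\quad\qq_j*f\sim\qq_j*f'
\end{equation}
for spherical functions $f,f'$ of the same degree on the two groups $\GL_n(A)$. Start from Proposition~\ref{prop:anchor} and use \eqref{eq:hq}. We find that the functions $\hh_k=\one_{M_{2n}(\oo)}\one_{\{\ell=k\}}$ on the two sides match for every $k$. For a given $\delta$, take $k=v(\det\z)$ and compare the coefficients of $X^0$. This gives $\one_K\sim\one_K$.

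Now use the usual ring structure, so that $A=F$ and $N=2n$ on both sides. The involution $\dagger$ fixes each $K$-double coset, and truncation by $v(\det)$ preserves matching. So \eqref{eq:module} holds for $\cH$ as well. By \eqref{eq:hq}, $f\sim f$ for every $f$ in the image of the Hall algebra of $\oo$, that is, for every $f\in\cH$ supported on integral matrices. Finally, scaling by a power of $\pi$ preserves matching.
\end{proof}

\section{The Fourier Transform}\label{sec:global}

The matrices $\zeta_i$ have entries in $\FF_0$. They define the objects of \S\ref{ss:pairs} over any number field $\FF\supset\FF_0$ and over its completions.

\subsection{The good places}
Call a finite place $v$ \emph{good} if $\zeta_1,\zeta_2$ are integral at $v$ with unit discriminants. The last case of the next proof is Guo's reduction to base change \cite{Guo}.

\begin{lemma}\label{lem:good}
At a good place, the indicator function of $\pi_v^kM_{2n}(\oo_v)$ matches itself for every $k$.
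\end{lemma}

\begin{proof}
By scaling we may take $k=0$. If $E_1$ is split, then $\Omega=1$, and we apply Lemma~\ref{lem:split}, where now $k_1,k_2$ can be chosen in $\GL_2(\oo_v)$. If $E_2$ is split, we first exchange the two algebras by $\dagger$ and then do the same. Here too $\Omega=1$, since $\omega^-$ is a norm from $E_3\cong E_1$ by \eqref{eq:cellinv}.

Otherwise, after conjugating by $\GL_2(\oo_v)$, we have $E_1=E_2=E$ unramified and $E_3=E_0$. On the split side write $g=\left(\begin{smallmatrix}g_{11}&g_{12}\\g_{21}&g_{22}\end{smallmatrix}\right)$. On the nonsplit side, diagonalizing $\zeta_1$ puts $g$ in the same form, with $g_{11},g_{12}\in M_n(E)$, $g_{21}=\bar g_{12}$ and $g_{22}=\bar g_{11}$. The blocks of a regular $g$ are invertible. Put
\[
\tau=g_{12}g_{22}^{-1}g_{21}g_{11}^{-1}.
\]
On both sides $\det g=\det(g_{11}g_{22})\det(1-\tau)$. On both sides the invariant is the characteristic polynomial of $t'+(t-t')(1-\tau)^{-1}$, where $t,t'$ are the suitably ordered roots of $e$. So $\delta$ and $v(\det g)$ determine the class of $\tau$ and the integers $i=v(\det g_{11}g_{22})$ and $j=v(\det g_{12}g_{21})$.

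On the split side $\Omega(g)=\eta(\det g_{21}g_{22})$. The corresponding coefficient of the orbital series is thus the orbital integral on $\GL_n$, at $\tau$, of
\begin{equation}\label{eq:bc}
\sum_{i_1+i_2=i,\ j_1+j_2=j}(-1)^{i_2+j_2}\,\hh_{j_1}*\check\hh_{i_2}*\hh_{j_2}*\check\hh_{i_1}.
\end{equation}
On the nonsplit side it is the twisted orbital integral of $\hh^E_j*\check\hh^E_i$ at $g_{12}\bar g_{11}^{-1}$, whose norm is $\tau$. Here $\hh^E_j$ is $\hh_j$ for $A=E$, and vanishes for odd $j$.

The base change homomorphism squares the variables. On the Hall algebra it is $u_\mu\mapsto q_v^{-2n(\mu)}P_\mu(x_1^2,x_2^2,\dots;q_v^{-2})$, the map which also underlies the Hermitian Hall module of \cite{SV}. Since $1-x^2Y^2=(1-xY)(1+xY)$, it sends $\hh^E_j*\check\hh^E_i$ to \eqref{eq:bc}. The base change fundamental lemma \cite[Chapter 1, Theorem 4.5]{AC} says that the orbital integral of the image of a spherical function equals the twisted orbital integral when $\tau$ is a norm, and vanishes otherwise. This is the required matching.
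\end{proof}

\subsection{Poisson summation}
Let $v_0$ be the place of $\FF_0$ with completion $F$. Choose two finite places $u_1,u_2$ at which $E_1$ splits and the additive character is unramified. Call $g$ \emph{elliptic} if its invariant is regular and irreducible.

At $u_1$ fix a nonzero $\Phi_{u_1}\ge0$ supported on elliptic elements with $v(\det)$ equal to some $k$. The integral of $\widehat\Phi_{u_1}$ over $\{v(\det)=-2n-k\}$ does not change if we average $\Phi_{u_1}$ over $K\times K$. So it is nonzero, by \eqref{eq:Ff}. Since $\Omega=1$ at $u_1$, Lemma~\ref{lem:weyl} gives a nonempty open set $W_1$ of regular polynomials on which $O_\delta[\widehat\Phi_{u_1}]\ne0$. Let $W_2$ be the set of regular irreducible polynomials at $u_2$.

Let $S\not\ni v_0$ be a finite set of places containing $u_1,u_2$ and all other places that are not good, apart from $v_0$. By weak approximation, choose a quadratic extension $\FF/\FF_0$ which splits at $v_0$ and is locally isomorphic to $E_1$ at each place of $S$. Then $\FF$ has two places $v_1,v_2$ above $v_0$, each with completion $F$. Every other place of $\FF$ is good or splits $E_1$. The places $u_i$ split in $\FF$, and we use the same letter for one place above each.

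\begin{lemma}\label{lem:product}
Let $\delta\in\FF[T]$ lie in $W_i$ at $u_i$, and be realized at every place other than $v_1,v_2$. If $\Phi_{v_i}\sim\Phi'_{v_i}$ for $i=1,2$, then
\[
O_\delta[\widehat\Phi_{v_1}]\,O_\delta[\widehat\Phi_{v_2}]=O'_\delta[\widehat{\Phi'}_{v_1}]\,O'_\delta[\widehat{\Phi'}_{v_2}].
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:fourier} from Lemma~\ref{lem:product}]
Each coefficient of an orbital series is locally constant in $\delta$, and the series of a fixed function begin in a uniformly bounded degree. The realized polynomials form an open and closed subset of the regular ones. So we may argue by approximation.

Suppose first that a regular polynomial over $F$ is not realized. Approximate it by $\delta\in\FF_0[T]$ lying in $W_1$ and $W_2$. Include in $S$ the finitely many places other than $v_0$ at which $\delta$ is not realized. Above them $E_1$ splits, so the lemma applies. Taking the same matching pair at $v_1$ and $v_2$ gives $O_\delta[\widehat\Phi]^2=0$, as required.

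Now take two realized polynomials $\delta_1,\delta_2$ over $F$, and any $S$ as above. By weak approximation in $\GL_{2n}(\FF)$, there is a rational $\xi$ with $\delta'_\xi$ close to $\delta_i$ at $v_i$ and in $W_i$ at $u_i$. This invariant is realized everywhere. Hence
\[
O_{\delta_1}[\widehat\Phi_1]\,O_{\delta_2}[\widehat\Phi_2]=O'_{\delta_1}[\widehat{\Phi'_1}]\,O'_{\delta_2}[\widehat{\Phi'_2}]
\]
for any two matching pairs. Equal data in the two factors give $O_\delta[\widehat\Phi]=\pm O'_\delta[\widehat{\Phi'}]$ in the field $\mathbb C((X))$. Unequal data then show that the sign is the same whenever these series are nonzero.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:product}]
\emph{Test functions.} We have already chosen $\Phi_v$ at $v_1,v_2,u_1$. At $u_2$, and at the remaining places that are not good, choose $\Phi_v$ so that $\widehat\Phi_v$ is smooth, nonnegative, compactly supported, and not identically zero on the orbit of $\delta$. At $u_2$ we also require $\widehat\Phi_v$ to have elliptic support.

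At $u_1$ and at these further places, $E_1$ splits. Let $\Phi'_v$ be the transport of $\Phi_v$ by Lemma~\ref{lem:split}, rescaled to account for Haar measures. Everywhere else let both functions be $\one_{M_{2n}(\oo_v)}$. By Lemma~\ref{lem:good}, the components of $\Phi=\otimes\Phi_v$ and $\Phi'=\otimes\Phi'_v$ match at every place. The components of their Fourier transforms match away from $v_1,v_2$. At archimedean places, matching means that the orbital integrals are identified by the change of variables of Lemma~\ref{lem:split}.

\emph{The global integrals.} Let $\mathbb H=H_a\times H_b$, let $Z$ be the diagonally embedded scalars, and put $|h|=|\det h_b/\det h_a|_{\A}$. For $\chi\in C_c(\mathbb R_{>0})$ define, on the split side,
\[
\Theta(\Phi,\chi)=\int_{Z(\A)\mathbb H(\FF)\backslash\mathbb H(\A)}\chi(|h|)\,\eta(\det h_b)\sum_{\xi\in M_{2n}(\FF)}\Phi(h_a^{-1}\xi h_b)\,dh .
\]
Define $\Theta'$ on the nonsplit side in the same way, without $\eta$. For each of our four functions only elliptic $\xi$ contribute, because of the places $u_1$ and $u_2$.

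These integrals converge absolutely. Indeed, let $D$ be a maximal split torus of $\{\det h_a=\det h_b\}/Z$, and write the action on the right. Suppose $\xi$ is elliptic and $\xi\lambda(t)$ has a limit as $t\to0$, for a cocharacter $\lambda$ of $D$. The limit has the same determinant and invariant as $\xi$, and is fixed by $\lambda$. Its stabilizer modulo $Z$ is anisotropic, so $\lambda$ is trivial. Thus $0$ is interior to the convex hull of the weights of $D$ occurring in $\xi$.

Let $D_\infty$ be the group of positive real points of $D$, embedded diagonally at infinity. It follows that there are $\varepsilon,N>0$ with
\[
\|\xi t\|\gg\|t\|^\varepsilon\quad\text{and}\quad\|\xi t\|\gg\|t\|^{-N}\|\xi\|
\]
for $t\in D_\infty$ and elliptic $\xi$ in a fixed lattice. By reduction theory, the domain of integration is covered by $D_\infty C$ with $C$ compact. There the sum of absolute values decays faster than any power of $\|t\|$, which proves convergence.

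Poisson summation, followed by the substitution $h\mapsto(h^\dagger)^{-1}$, gives
\begin{equation}\label{eq:poisson}
\Theta(\widehat\Phi,\chi)=\Theta(\Phi,\chi^*),\qquad\chi^*(t)=t^{2n}\chi(t^{-1}),
\end{equation}
and likewise for $\Theta'$.

Unfolding writes $\Theta(\Phi,\chi)$ as a sum over regular irreducible $\tilde\delta$, with fields $\tilde L$, of the terms
\[
\vol(\A^\times\tilde L^\times\backslash\A_{\tilde L}^\times)\int\chi\,dm_{\tilde\delta}(\Phi).
\]
Here $m_{\tilde\delta}(\Phi)$ is the convolution, on $\mathbb R_{>0}$, of the images of the local orbital measures weighted by $\Omega\Phi_v$ under $|\det|_v$. We have used the product formulas for $\det\xi$ and $\Omega(\xi)$. At a finite place, this image is the orbital series with $X^k$ read as the point mass at $q_v^{-k}$.

The same expansion holds for $\Theta'$. By the Hasse principle for $B_{\tilde\delta}$, a polynomial is realized globally if and only if it is realized at every place. So the expansions of $\Theta(\Phi,\chi^*)$ and $\Theta'(\Phi',\chi^*)$ agree term by term. By \eqref{eq:poisson},
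\begin{equation}\label{eq:thetahat}
\Theta(\widehat\Phi,\chi)=\Theta'(\widehat{\Phi'},\chi).
\end{equation}

\emph{Isolating one orbit.} The functions in \eqref{eq:thetahat} have compact support, and $\chi$ bounds $|\det|_\A$ from below. A fixed power of $\det g$ times the invariant of $g$ is polynomial in $g$. So the contributing $\tilde\delta$ have bounded height, and are finite in number.

Multiply both Fourier transforms at $u_2$ by the indicator function of the elements with invariant in a small compact open neighbourhood of $\delta$. This is again an allowed choice of test functions. It removes every term except that of $\delta$, and does not change that term. As $\chi$ was arbitrary, $m_\delta(\widehat\Phi)=m'_\delta(\widehat{\Phi'})$.

Let $\mu$ be the difference of the two sides of the lemma, viewed as a measure. We have shown that $\mu*\mu_1*\nu=0$, where $\mu_1$ is the factor at $u_1$ and $\nu$ collects the remaining places. By our hypotheses, $\mu_1\ne0$, and $\nu$ is a nonzero positive measure with support bounded above. Nonzero Laurent series are invertible, so $\mu\neq0$ would force $\nu=0$. Hence $\mu=0$.
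\end{proof}

\section{The Central Derivative}\label{sec:AFL}

Throughout this section $\delta$ is regular, irreducible and not realized. Then $B_\delta$ is a division algebra on the nonsplit side. So $E_1\otimes L$ is a field and $e(T)$ has odd valuation in $L$. Consequently $r_L$ is odd, $v(\det\z)$ is odd, and $T$ is integral. Write $M=M_n(F)$, and fix $\gamma\in M$ with characteristic polynomial $\delta$.

\subsection{Two lemmas on lattices}

\begin{lemma}\label{lem:vanish}
Let $f$ be a right $K$-invariant function on $G$. If $O_\delta(f)$ converges absolutely, it is zero.
\end{lemma}

\begin{proof}
Put $\phi(g\oo^{2n})=\int_{H_0}f(h_0g)\,dh_0$. Up to sign, $O_\delta(f)$ is the sum of $(-1)^{[\oo^{2n}:\La]}\phi(\La)$ over $\La\in\Gamma\backslash\cL_3$. The map $\La\mapsto\z\La$ permutes this set and reverses the sign. It remains to see that $\z\La\in H_0\La$.

Since $\z$ is block antidiagonal, it is enough to find a block antidiagonal element which stabilizes $\La$. By the Iwasawa and Cartan decompositions, we may take $\La=u(x)\oo^{2n}$ with $x$ diagonal, and so reduce to $n=1$. If $x\in\oo$, use $(t,t')\mapsto(t',t)$. Otherwise use $(t,t')\mapsto(xt',t/x)$.
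\end{proof}

The next count is modelled on the enumeration of subspaces by dimension sequence in \cite{BCRR}. We use that a lattice of rank $n$, over a discrete valuation ring with residue field $\mathbb F_q$, has $O(q^{(n-1)j})$ sublattices, or overlattices, of colength $j$.

\begin{lemma}\label{lem:count}
The sums
\[
\sum_{\La\in\Gamma\backslash\cL_3}q^{-n[\oo_0\La:\La]}\qquad\text{and}\qquad\sum_{W\bmod\Gamma}q^{-n[W+W\gamma:W]}
\]
converge, where $W$ runs over lattices of row vectors in $F^n$.
\end{lemma}

\begin{proof}
Let $R_i$ be $\oo_0$ for odd $i$ and $\oo_3$ for even $i$. Put $\La^{(0)}=\La$, $\La^{(i)}=R_i\La^{(i-1)}$ and $k_i=[\La^{(i)}:\La^{(i-1)}]$. Since $T$ is integral, $\oo_0$ and $\oo_3$ generate an order in $M_2(L)$. So for some fixed $N$, the lattice $\La^{(N)}$ is stable under this order. There are finitely many such lattices modulo $\Gamma$.

The lattice $\La^{(i-1)}$ is $R_{i+1}$-stable, so it lies in the largest $R_{i+1}$-stable sublattice of $\La^{(i)}$. By \eqref{eq:circ} it has colength $j=k_i-k_{i+1}$ there. Given $\La^{(i)}$ and $k_i$, this leaves $O((j+1)q^{(n-1)j})$ choices. Multiply these bounds and sum over $k_1\ge\dots\ge k_N\geq k_{N+1}=0$. The number of classes with $k_1=k$ is at most $q^{(n-1)k}$ times a polynomial in $k$, so the first sum converges.

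For the pair attached to $u(\gamma)$ and a lattice $W$ of column vectors, $\La=u(\gamma)(W\oplus W)$ lies in $\cL_3$, and $[\oo_0\La:\La]=[W+\gamma W:W]$. Applying this to the transpose of $\gamma$ bounds the second sum.
\end{proof}

\subsection{The logarithm of the determinant}
On $M$ we use the Fourier kernel $\psi(\tr x\xi)$ and the additive measure giving $M_n(\oo)$ volume one. For $\Phi\in C_c^\infty(M)$, define $\cD\Phi$ by
\[
\widehat{\cD\Phi}(\xi)=v(\det\xi)\,\widehat\Phi(\xi).
\]
This operator commutes with translation and conjugation. A change of variables gives
\begin{equation}\label{eq:anomaly}
\cD[x\mapsto\Phi(mxm')](0)=\cD\Phi(0)+v(\det mm')\,\Phi(0)\qquad(m,m'\in\GL_n(F)).
\end{equation}

For a lattice $W$ of row vectors, let $M_W$ be the set of matrices with rows in $W$, and put $\phi_W=\vol(W)^{-n}\one_{M_W}$. Then $\widehat\phi_W$ is the indicator function of $\{W\xi\subset\oo^n\}$. Applying \eqref{eq:length} to the module $\oo^n\xi^{-1}/W$, we obtain
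\[
\cD\phi_W=\log_q\vol(W)\,\phi_W+\sum_{W'\supsetneq W}(q;q)_{r(W'/W)-1}\,\phi_{W'}.
\]
The coefficients in the sum are bounded, and $\sum_{W'\supset W''}\vol(W')^{-n}$ is a constant times $\vol(W'')^{-n}$. Hence
\begin{equation}\label{eq:bound}
|\cD\phi_W(x)|\le C\vol(W+\oo^nx)^{-n}\qquad(x\notin M_W),
\end{equation}
with $C$ depending only on $n$ and $q$. Put $\den(x)=\vol(\oo^n+\oo^nx)$. Every $\Phi$ is a combination of translates of some $\phi_W$, so
\begin{equation}\label{eq:decay}
|\cD\Phi(x)|\le C_\Phi\den(x)^{-n}.
\end{equation}

Write $O_\gamma(\Phi)=\int_{\GL_n(F)/L^\times}\Phi(x\gamma x^{-1})\,d^\times x$ for the usual orbital integral. If $W=\oo^nx$, then $\den(x\gamma x^{-1})=q^{[W+W\gamma:W]}$. So $O_\gamma(\cD\Phi)$ converges absolutely, by Lemma~\ref{lem:count}.

\begin{lemma}\label{lem:resultant}
Suppose the orbital integrals of $\Phi\in C_c^\infty(M)$ vanish near $\gamma$. Let $\mu_\Phi$ be the image of $\Phi(y)\,dy$ under the characteristic polynomial. Then
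\[
O_\gamma(\cD\Phi)=\frac{r_L}{\kappa_n(q)}\int|\Res(\delta,P)|^{-1}d\mu_\Phi(P).
\]
\end{lemma}

\begin{proof}
The orbit of $\gamma$ is closed and $O_\gamma(\Phi)=0$. So we can make $\Phi$ vanish on the orbit by subtracting finitely many differences of conjugate functions. This changes neither side. By linearity, we may then assume that $\Phi(y)=\phi_{W}(y-y_0)$, with support disjoint from the orbit.

For $y$ in the support, the map $A_y:x\mapsto x\gamma-yx$ on $M$ has determinant $\pm\Res(\delta,\det(T-y))$. This is nonzero, as $\delta$ is irreducible. Note that $A_y$ commutes with right multiplication by $L=F[\gamma]$.

Let $\varpi_L$ generate $\Gamma$, choose a right $\oo_L$-lattice $B\subset M$, and put $\rho=\one_B-\one_{B\varpi_L}$. Then $\sum_{t\in\Gamma}\rho(xt)=1$ for $x\ne0$. We compute in two ways the limit, as $k\to\infty$, of
\[
J_k=\int_M\int_M\Phi(y)\,\rho(x)\,\cD\phi_{\pi^k\oo^n}(A_yx)\,dx\,dy .
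\]

Integrate first over $x$. Only finitely many lattices $B'=A_yB$ occur. For large $k$, the integral of $\rho(x)\cD\phi_{\pi^k\oo^n}(A_yx)$ is therefore
\[
|\det A_y|^{-1}\,\cD(\one_{B'}-\one_{B'\varpi_L})(0)=r_L\,|\det A_y|^{-1},
\]
by \eqref{eq:anomaly} and $v(\det\varpi_L)=r_L$. So $J_k$ tends to $r_L\int|\Res(\delta,P)|^{-1}d\mu_\Phi(P)$.

Now integrate first over $y$. For invertible $x$ we get
\[
\rho(x)\,\cD\phi_{Wx+\pi^k\oo^n}(A_{y_0}x).
\]
For fixed $x$ and large $k$, this equals $\rho(x)|\det x|^{-n}\cD\Phi(x\gamma x^{-1})$. Here we used \eqref{eq:anomaly} and $\Phi(x\gamma x^{-1})=0$.

To pass to the limit, note that $A_yx$ stays away from $0$ for $x,y$ in the supports of $\rho,\Phi$. So for large $k$, uniformly in $x$, we have $A_{y_0}x\notin M_{Wx+\pi^k\oo^n}$, and \eqref{eq:bound} applies. The lattice $Wx+\oo^nA_{y_0}x$ contains $\pi^i(\oo^nx+\oo^nx\gamma)$ for a fixed $i$. The integrand is thus bounded by a constant times $\rho(x)|\det x|^{-n}\den(x\gamma x^{-1})^{-n}$.

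Since $|\det x|^{-n}dx=\kappa_n(q)\,d^\times x$, this bound is integrable by Lemma~\ref{lem:count}. By dominated convergence, $J_k$ tends to $\kappa_n(q)O_\gamma(\cD\Phi)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:derivative}]
Define a right $K$-invariant function on $G$ by
\[
\cD f(g)=\cD[y\mapsto f(u(y)g)](0).
\]
We first show that $O_\delta(\cD f)=0$. The function $y\mapsto f(u(y)h_0)$ vanishes unless $h_0$ lies in a compact subset of $H_0$, and only finitely many such functions occur. So \eqref{eq:decay} gives
\[
\int_{H_0}|\cD f(h_0u(x))|\,dh_0\le C\den(x)^{-n}.
\]
Every lattice is $H_0$-equivalent to some $\La=u(x)\oo^{2n}$, and $\den(x)=q^{[\oo_0\La:\La]}$. By Lemma~\ref{lem:count}, $O_\delta(\cD f)$ converges absolutely. By Lemma~\ref{lem:vanish}, it is zero.

Let $\chi_R$ be the indicator function of $\{v(\omega^-)\le R\}$, which depends only on the bottom rows. In the coordinates \eqref{eq:cell}, put
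\[
\Phi_R(y)=\int_{\GL_n(F)}\int_{H_3}(\chi_Rf)(\diag(m,1)u(y)h)\,\eta(\det h)\,dh\,d^\times m .
\]
This lies in $C_c^\infty(M)$. The substitution $h_0^{-1}=\diag(mx,x)$, $h_3=x^{-1}h$ gives $O_\gamma(\Phi_R)=O_\delta(\chi_Rf)$, and the same holds at all invariants near $\delta$. By \eqref{eq:omega}, for large $R$ we have $\chi_Rf=f$ above a fixed neighbourhood of $\delta$. Lemma~\ref{lem:vanish} applies to all nearby invariants, so $\Phi_R$ satisfies the hypothesis of Lemma~\ref{lem:resultant}.

By \eqref{eq:cellinv}, the weight $|\omega^-/\omega^+|^{s/2}$ on the orbit is $|\det m|^{-s}|\det e(\gamma)|^{-s/2}$. Since $O_\delta(f)=0$, it follows that $\partial O_\delta(f)=O_\delta(v(\det m)f)$. Replacing $y$ by $y+y'$ multiplies $g$ on the left by $u(my')$. So \eqref{eq:anomaly} gives, for large $R$,
\[
O_\gamma(\cD\Phi_R)=O_\delta(\chi_R\,\cD f)+\partial O_\delta(f).
\]
The first term on the right tends to $0$ as $R\to\infty$.

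Comparing with additive measure on the rows of $g$ shows that
\[
dg=\kappa_{2n}(q)^{-1}\kappa_n(q)^2\,d^\times m\,dy\,dh .
\]
Let $\mu$ be the image of $\Omega f\,dg$ under $\delta_g$. Then $\mu_{\Phi_R}$ tends to $\kappa_{2n}(q)\kappa_n(q)^{-2}\mu$ in total variation. For large $R$, all these measures are supported in one compact set not containing $\delta$, on which $|\Res(\delta,\cdot)|^{-1}$ is bounded. Lemma~\ref{lem:resultant} now gives
\begin{equation}\label{eq:almost}
\partial O_\delta(f)=r_L\,\frac{\kappa_{2n}(q)}{\kappa_n(q)^3}\int|\Res(\delta,P)|^{-1}d\mu(P).
\end{equation}

By Theorem~\ref{thm:FL} and Lemma~\ref{lem:weyl}, $\mu$ is $c/c'$ times the image of $f\,dg$ under $\delta'_g$. To find $c/c'$, apply Lemma~\ref{lem:weyl} to the matching functions of Proposition~\ref{prop:anchor}, weighted by $|\det g|^{2n}$. This shows that $c/c'$ is the ratio of the additive volumes of $\cU_{03}$ and $\cU_{12}$, which is $\kappa_n(q)^2/\kappa_n(q^2)$. Substituting in \eqref{eq:almost} gives the constant $r_Lc_0$.
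\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:AFL}]
The algebra $B_\delta$ embeds in the division algebra $\operatorname{End}(\mathbb X)\otimes F$. So $\delta$ is irreducible and not realized. Now combine Proposition~\ref{prop:derivative} for $f=\one_K$ with \eqref{eq:HL}.
\end{proof}

\end{document}
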